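# Efficient transmission of quantum information at capacity under adversarial errors

Claude

*Autonomous unpublished manuscript*

## 1 Abstract

We construct quantum codes of optimal rate against a jammer who may read and arbitrarily corrupt any fraction $p$ of the transmitted qubits, choosing them adaptively. Encoding and decoding take polynomial time, no shared key is used, and the error vanishes in diamond norm. We show that for every $p$ the optimal rate equals the quantum capacity of the depolarizing channel with error probability $p$. In every fixed local dimension, the same method gives polynomial-time codes at all rates below the quantum Hamming bound. The qubit construction rests on simultaneous transmission of classical and quantum information. The sender's private randomness travels as a classical message at no cost in quantum rate, and we prove that there is always enough of it to hide the code from the jammer.

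## 2 Introduction

Quantum codes can withstand many more adversarial errors when a vanishing recovery error is allowed. Crépeau, Gottesman and Smith [9] showed this for alphabets that grow with the block length. Bergamaschi, Golowich and Gunn [4] obtained efficient codes approaching the quantum Singleton bound. Their alphabet grows as the gap to that bound shrinks, and so does the alphabet of the recent list-decodable codes of [17]. This route passes through list decoding. Over a fixed alphabet, efficient list decoding at capacity is open even for classical codes [20]. Efficient approximate qubit codes of nearly optimal rate are known for erasures [3].

For adversarial errors on qubits, the best rate in the literature is the hashing rate $1-h(p)-p\log 3$. Leung and Smith [21] attained it with a short secret key. They asked whether the key can be removed, whether coding can be made efficient, and whether the capacity with a short key equals that of the depolarizing channel. Ma, Tan and Wright [23] removed the key using Haar random codes. Neither construction has a known efficient decoder. The depolarizing capacity is known to exceed the hashing rate for some $p$ [15].

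We answer all three questions affirmatively for jammers who corrupt at most $pn$ of the $n$ qubits. Our model contains the one defined in [4, 9] and also allows the corrupted positions to be chosen adaptively. The model of [21, 23] is wider still, since it allows coherent superpositions of different error locations. We make no claim about that model.

Our starting point is the code construction of Boche, Janßen and Saeedinaeeni [7], which builds on Devetak and Shor [12]. A random entanglement transmission code has a product state as its average input. A classical message can therefore be placed on top of it and decoded first by a gentle measurement, even when the channel is uncertain. We use this classical message to carry *the sender's private choice of a random code*. Three further steps are needed.

1. The classical rate must suffice to hide the choice from the jammer. This follows from an entropy inequality between depolarizing and erasure noise (Lemma 8). The principle is that of "sufficiently myopic" classical jammers [13].
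2. The jammer must be unable to imitate a codeword. We give every near-optimal input state a watermark that costs almost no rate and cannot be forged (Lemma 9). This plays the role that non-symmetrizability has in [10].
3. The code must be efficient. We use inner codes of logarithmic length and scatter them by one of polynomially many permutations, which the receiver finds by trial. Short inner codes under a private permutation were used in [14] against classical jammers who do not see the codeword; see also [18]. We reduce the number of permutations by Ahlswede's elimination technique [1], in the operator form of [6, 7].

Section 4 states the results. Section 5 constructs the inner codes. Section 6 proves the converse and then the direct part. The results we quote are collected in Appendix A.

## 3 Notations and conventions

Logarithms are to base two and $h$ is the binary entropy. A *site* is a copy of $\mathcal H=\mathbb C^q$. We write $\pi$ for the maximally mixed state and $\tau$ for the normalized trace. For a set $T$ of sites, $\tau_{T^c}$ is the normalized partial trace over the sites outside $T$. An operator is *supported on* $T$ if it acts as the identity elsewhere. The map $V(\cdot)V^\dagger$ is denoted by $[V]$.

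The symbols $S$, $D$ and $I_c$ denote entropy, relative entropy and coherent information. For a state $\sigma$ in dimension $d$ we put
$$\Delta(\sigma):=\log d-S(\sigma).$$
Reference systems are called $M$, and $\Phi$ is a maximally entangled state. The entanglement fidelity of a completely positive map is $F(\mathcal N):=\mathrm{tr}\,\Phi(\mathrm{id}\otimes\mathcal N)(\Phi)$.

*Weyl operators* are tensor products of powers of the shift and clock operators. For $q=2$ they are the Pauli operators. They form an orthonormal basis for the inner product $\tau(K^\dagger K')$. The *weight* of a Weyl operator is the size of its support. Let $\mathsf G_n$ be the finite group, modulo phases, generated by permutations of $n$ sites and single-site Clifford unitaries.

The qubit depolarizing channel is
$$\mathcal D_p(\rho):=(1-p)\rho+\tfrac p3(X\rho X+Y\rho Y+Z\rho Z)=\lambda\rho+(1-\lambda)\pi,\qquad\lambda=1-\tfrac{4p}3 .$$
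Its quantum capacity is $Q(\mathcal D_p)$. For $\alpha\le\beta\le1/4$, the channel $\mathcal D_\beta$ is $\mathcal D_\alpha$ followed by another depolarizing channel.

One identity will be used twice. Let $\mathcal P$ be a channel on $k$ input sites, with Stinespring isometry $V$ and $\sigma:=(\mathrm{id}\otimes\mathcal P)(\Phi)$. Let $O$ and the operators $K_i$ be supported on $T$. With $y:=\sum_iK_iV|i\rangle$ and $\hat K:=\sum_i\langle i|_M\otimes K_i$, we have
$$\langle y|O|y\rangle=q^k\,\mathrm{tr}\big(O\hat K\sigma_{MT}\hat K^\dagger\big).\tag{1}$$
This holds because $\mathcal P(|i\rangle\langle j|)=q^k\langle i|\sigma|j\rangle_M$. If $\sigma_{MT}$ is replaced by $\pi$, the right side becomes $\sum_i\tau(K_i^\dagger OK_i)$.

## 4 Basic definitions and main results

### 4.1 The adversarial channel

**Definition 1.** A *$t$-local attack* is a channel on $n$ sites with a Kraus representation in which every Kraus operator is supported on at most $t$ sites. The support may differ from one Kraus operator to another.

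This covers every channel acting on a fixed set of $t$ sites. It also covers a jammer with unlimited quantum memory and computing power who takes $t$ sites one after another, choosing each position from earlier measurement results.

**Definition 2.** An $(n,k,t,\epsilon)$ *code* is a pair of channels, $\mathcal P$ from $k$ sites to $n$ sites and $\mathcal R$ back, such that
$$\tfrac12\|\mathcal R\circ\mathcal A\circ\mathcal P-\mathrm{id}\|_\diamond\le\epsilon$$
for every $t$-local attack $\mathcal A$. A rate $R$ is *achievable at* $p$ if for all large $n$ there are $(n,k,\lfloor pn\rfloor,\epsilon_n)$ codes with $k\ge Rn$ and $\epsilon_n\to0$. For qubits, $Q_{\mathrm{adv}}(p)$ is the supremum of the achievable rates.

**Definition 3.** A rate $R$ is *efficiently achievable at* $p$ if for every $a\in\mathbb N$ there is a probabilistic classical algorithm with the following behaviour. Given $n$, it runs in time polynomial in $n$ and outputs quantum circuits for $\mathcal P$ and $\mathcal R$. With probability tending to one, these form an $(n,k,\lfloor pn\rfloor,n^{-a})$ code with $k\ge Rn$.

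The circuits are public, and the attack may depend on them. Sender and receiver share no secret.

Our first main result is the following.

**Theorem 4.** *Let $q=2$ and $0<p<1$. Then*
$$Q_{\mathrm{adv}}(p)=Q(\mathcal D_p),$$
*and every rate $0<R<Q(\mathcal D_p)$ is efficiently achievable at $p$.*

For general $q$, the quantum Hamming rate is
$$R_q(p):=1-\frac{h(p)+p\log(q^2-1)}{\log q}.$$

**Theorem 5.** *Let $q\ge2$ and $0<p<1/2$. Every rate $0<R<R_q(p)$ is efficiently achievable at $p$.*

**Remark 6.** The algorithm, including the degree of its running time, depends on $q,p,R$ and $a$. The proof of Theorem 4 does not need the numerical value of $Q(\mathcal D_p)$.

### 4.2 Inner codes

Both theorems are derived from short codes whose decoder is allowed to reject.

**Definition 7.** A $(w,k,v,\epsilon)$ *inner code* consists of a channel $\mathcal P$ from $k$ to $w$ sites and a completely positive, trace non-increasing map $\mathcal R$ back. With $\sigma:=(\mathrm{id}\otimes\mathcal P)(\Phi)$ and the acceptance operator $\Lambda:=\mathcal R^*(\mathbb 1)$, we require:

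- **(C) Correction.** For every Weyl operator $e$ of weight at most $v$, and $g$ uniform in $\mathsf G_w$, we have $\mathbb E_gF(\mathcal R\circ[g^\dagger eg]\circ\mathcal P)\ge1-\epsilon$.
- **(H) Hiding.** $\sigma_{MT}\ge(1-\epsilon)\pi$ whenever $|T|\le v$.
- **(U) Unforgeability.** $\tau_{T^c}(\Lambda)\le\epsilon\mathbb 1$ whenever $|T|\le v$.

A pair $(R,\beta)$ is *admissible* if there are $b\in\mathbb N$ and $c>0$ such that the following holds for all large multiples $w$ of $b$. A $(w,\lceil Rw\rceil,\lfloor\beta w\rfloor,2^{-cw})$ inner code can be computed in time $2^{O(w)}$, with success probability tending to one.

Property (U) says that a maximally mixed block is rejected, whatever is written on $v$ of its sites.

All three properties survive perturbations of $\mathcal P$ and $\mathcal R$ of diamond norm $q^{-5w}$, after decreasing $c$. Sampling and matrix computations can therefore be done to finite precision.

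Lemmas 11 and 12 supply admissible pairs. Lemma 14 turns them into efficient codes, and Lemma 13 is the converse.

## 5 Random inner codes

In Sections 5.1 and 5.2 we take $q=2$. A *$\beta$-random set* contains each site independently with probability $\beta$.

### 5.1 Input states

Suppose a state $\rho$ is conjugated by a uniformly random Pauli operator. The receiver's Holevo information about that operator is $\Delta(\mathcal D_\beta^{\otimes b}(\rho))$. A jammer holding the sites in $T$ has information $\Delta(\rho_T)$. The next lemma compares the two. A classical comparison of this kind appears in [24]. The second-derivative method is that of [2, 16].

**Lemma 8.** *Let $\beta\le1/4$, let $\rho$ be a state of $b$ qubits, and let $T$ be $\beta$-random. Then*
$$\mathbb E_T\,\Delta(\rho_T)\le\Delta\big(\mathcal D_\beta^{\otimes b}(\rho)\big).$$

*Proof.* Let $\xi$ be a state of a qubit $A$ and a further system $B$. Put
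$$\omega_0:=\pi\otimes\xi_B,\qquad X:=\xi-\omega_0,\qquad\omega_s:=\omega_0+sX,\qquad f(s):=D(\omega_s\|\omega_0).$$
We work on the support of $\omega_0$, which contains that of $\xi$. Then $f(0)=f'(0)=0$, and for $s<1$,
$$f''(s)=\Omega(\omega_s),\qquad\Omega(\omega):=\frac1{\ln2}\int_0^\infty\mathrm{tr}\big[X(\omega+u)^{-1}X(\omega+u)^{-1}\big]\,du.$$
The function $\Omega$ is homogeneous of degree $-1$ and non-increasing in the operator order. The operator $\omega_s/(1-s)=\omega_0+\frac s{1-s}\xi$ increases with $s$. Hence $j(s):=(1-s)f''(s)$ is non-increasing.

Taylor's formula gives
$$f(1)=\int_0^1j(s)\,ds,\qquad f(\lambda)=\int_0^1\frac{(\lambda-s)_+}{1-s}\,j(s)\,ds.$$
Both factors in the last integrand are non-increasing. By Chebyshev's integral inequality,
$$f(\lambda)\ge\big(\lambda+(1-\lambda)\ln(1-\lambda)\big)f(1).$$
For $\lambda=1-4\beta/3\ge2/3$, the coefficient is at least $(2-\ln3)/3>1/4$. Since $f(s)=\Delta(\omega_s)-\Delta(\xi_B)$, we obtain
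$$\Delta\big((\mathcal D_\beta\otimes\mathrm{id})(\xi)\big)\ge\beta\Delta(\xi)+(1-\beta)\Delta(\xi_B).$$
Applying this to the $b$ qubits in turn proves the claim. ∎

The watermark is a weak measurement of all parities of $\ell$ qubits. Its outcomes define a spin-glass energy, as in Sourlas' codes [25]. Noise shrinks the signal by a factor no smaller than $(2/3)^\ell$. A forger who controls a third of the qubits can only exploit fluctuations, and these shrink by the smaller factor $3^{-\ell/2}$.

**Lemma 9.** *For every $\delta>0$ and all large $b$, there are a measurement on $b$ qubits with Kraus operators $K_z$, and diagonal projections $\Theta_z$, with the following properties.*

1. *The channel $\sum_z[K_z]$ applies a random Pauli operator whose distribution has entropy at most $\delta b$.*
2. *For every input state, with probability at least $0.9$ the outcome $z$ and the post-measurement state $\rho_z$ satisfy*
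$$\mathrm{tr}\,\Theta_z\mathcal D_\alpha^{\otimes b}(\rho_z)\ge0.99\quad\text{for all }\alpha\le\tfrac14,\tag{2}$$
$$\|\tau_{T^c}(\Theta_z)\|\le0.01\quad\text{for all }|T|\le b/3.\tag{3}$$

*Proof.* Fix $\ell\ge3$ so large that $\eta:=256(3/4)^\ell$ satisfies $\eta\ell\le1$ and $h(\eta\ell/2)\le\delta$. Put
$$s:=\tfrac14(2/3)^\ell,\qquad J:=\tbinom b\ell,\qquad\theta:=\sqrt{\eta b/J}.$$
Then $3^{-\ell}\le s/2$, and $\theta<1$ for large $b$.

Let $I$ range over the $\ell$-element sets of sites. Label the computational basis by $x\in\{\pm1\}^b$, and write $x_I:=\prod_{i\in I}x_i$. For $z\in\{\pm1\}^J$ define
$$K_z:=\sum_x\prod_I\sqrt{\frac{1+\theta z_Ix_I}2}\;|x\rangle\langle x|,\qquad H_z(y):=\frac1{J\theta}\sum_Iz_Iy_I.$$
Let $\Theta_z$ project onto the basis vectors $y$ with $H_z(y)\ge2s$.

The averaged channel applies each operator $\prod_{i\in I}Z_i$ independently with probability $(1-\sqrt{1-\theta^2})/2\le\theta^2/2$. Each site lies in $J\ell/b$ of the sets, so it suffers a $Z$ error with probability at most $\eta\ell/2$. Subadditivity of entropy gives the first claim.

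For the second claim, only the diagonal of the input matters. We may draw $x$ from that diagonal and then draw $z$ given $x$. Fix $x$ and write $z_I=\theta x_I+\zeta_I$. The $\zeta_I$ are independent and centered, and each lies in an interval of length two. We have
$$H_z(y)=A(y)+B(y),\qquad A(y):=\frac1J\sum_Ix_Iy_I,\qquad B(y):=\frac1{J\theta}\sum_I\zeta_Iy_I.$$
Two random $\ell$-sets meet with probability at most $\ell^2/b$. Hence $A$ has variance at most $\ell^2/b$ under every product distribution of $y$.

*Proof of (2).* After depolarizing noise, $y_i=x_ie_i$ with independent signs $e_i$ of mean $\lambda\ge2/3$. Thus $\mathbb EA=\lambda^\ell\ge4s$, and $A\ge3s$ except with probability $\ell^2/(bs^2)$.

For each fixed $e$, Hoeffding's inequality gives $\Pr_z[B(xe)<-s]\le e^{-s^2\eta b/2}$. Let $\varphi_j(x,z)$ be the fraction of patterns $e$ with $j$ minus signs for which $B(xe)<-s$. For every $\alpha\le1/4$, the rejection probability given $(x,z)$ is at most
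$$\frac{\ell^2}{bs^2}+\sum_{j=0}^b\varphi_j(x,z).$$
This bound does not depend on $\alpha$, and its expectation tends to zero. Average it over $x$ given $z$ and apply Markov's inequality. Then (2) holds with probability tending to one.

*Proof of (3).* Fix $T$ with $|T|\le b/3$, fix $y_T$, and let $y_{T^c}$ be uniform. At most $3^{-\ell}J$ sets $I$ lie inside $T$, so $\mathbb E_yA\le s/2$. For $U\subseteq T^c$ put
$$\xi_U:=\sum_{I:\,I\setminus T=U}\zeta_I\,y_{I\cap T},$$
and let $n_U$ be the number of terms. Then
$$\mathbb E_yB=\frac{\xi_\emptyset}{J\theta},\qquad\mathrm{Var}_yB=\frac1{J^2\theta^2}\sum_{U\ne\emptyset}\xi_U^2.$$
The $\xi_U$ are independent and subgaussian with variance parameters $n_U$. In particular,
$$\Pr_z[\mathbb E_yB>s/2]\le\exp(-s^23^\ell\eta b/8)=e^{-2b}.$$
For $U\ne\emptyset$ we have $n_U\le\bar n:=J\ell/b$, so
$$\mathbb E\,e^{\xi_U^2/(4\bar n)}\le\big(1-n_U/(2\bar n)\big)^{-1/2}\le e^{n_U/(2\bar n)}.$$
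Since $\sum_Un_U=J$, Markov's inequality gives
$$\Pr_z\Big[\sum_{U\ne\emptyset}\xi_U^2>12J\ell\Big]\le e^{b/(2\ell)-3b}\le e^{-2b}.$$

There are at most $3^b$ pairs $(T,y_T)$. With probability tending to one, all of them satisfy $\mathbb E_yH_z\le s$, and the standard deviation of $H_z$ is at most $\ell/\sqrt b+\sqrt{12\ell/(\eta b)}$. Chebyshev's inequality gives $\Pr_y[H_z\ge2s]=O(1/b)$. These probabilities are the entries of the diagonal operator $\tau_{T^c}(\Theta_z)$, which proves (3). ∎

We now combine the two lemmas. The passage to a maximally mixed input through types follows [7].

**Lemma 10.** *Let $0<\beta<1/4$ and $0<R<Q(\mathcal D_\beta)$. There are $b\in\mathbb N$, a subspace $\mathcal G\subseteq\mathcal H^{\otimes b}$ and an operator $0\le\Theta\le\mathbb 1$ with the following properties. Here $\rho$ is maximally mixed on $\mathcal G$, and $\psi$ purifies $\rho$ with $\dim M=\dim\mathcal G$.*

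1. *$I_c(\rho,\mathcal D_\beta^{\otimes b})>Rb$.*
2. *$\mathbb E_T\Delta(\psi_{MT})<\Delta(\mathcal D_\beta^{\otimes b}(\rho))$ for $\beta$-random $T$.*
3. *$\mathrm{tr}\,\Theta\mathcal D_\alpha^{\otimes b}(\rho)>0.9$ for all $\alpha\le\beta$.*
4. *$\|\tau_{T^c}(\Theta)\|\le0.01+3.2|T|/b$ for all $T$.*

*Proof.* Write $Q:=Q(\mathcal D_\beta)$ and let $\delta>0$ be small. All coherent informations refer to tensor powers of $\mathcal D_\beta$. By Fact 15, for large $b_0$ there is a state of $b_0$ qubits of rank at most $2^{k_0}$ with
$$k_0\ge(Q-\delta)b_0,\qquad I_c\ge k_0-\delta b_0.$$

*Watermarking.* Purify this state and apply the measurement of Lemma 9. Depolarizing noise commutes with Pauli conjugations. So averaging over $z$ does not decrease the output entropy, and it raises the joint entropy of output and reference by at most $\delta b_0$. Concavity of conditional entropy gives $\mathbb E_zI_c(\rho_z)\ge k_0-2\delta b_0$.

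Each $\rho_z$ has rank at most $2^{k_0}$, so $I_c(\rho_z)\le k_0$. By Markov's inequality, $I_c(\rho_z)\ge k_0-4\delta b_0$ with probability at least $1/2$. Fix such a $z$ for which (2) and (3) also hold.

*Flattening.* Put $b_1:=ub_0$ and $k_1:=uk_0$ with $u$ large. In an eigenbasis of $\rho_z$, the state $\rho_z^{\otimes u}$ is a mixture of maximally mixed states on type classes. The entropy of the type is $O(\log u)$. Write $I_c$ as output entropy minus environment entropy. Mixing raises the first by at most $O(\log u)$ and does not lower the second. Hence the mean coherent information of the type classes is at least $k_1-5\delta b_1$.

By Markov's inequality again, with probability at least $1/2$ the type class has $I_c\ge k_1-10\delta b_1$. With probability tending to one, its single-copy marginals are within trace distance $0.01$ of $\rho_z$. Let $\rho_1$ be the state of a type class with both properties, and let $\psi_1$ be its minimal purification.

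Let $\Theta$ be the average of the $u$ copies of $\Theta_z$. It accepts $\mathcal D_\alpha^{\otimes b_1}(\rho_1)$ with probability at least $0.98$. Inequality (3) implies $\|\tau_{T^c}(\Theta_z)\|\le0.01+3|T|/b_0$ for every $T$. Therefore $\|\tau_{T^c}(\Theta)\|\le0.01+3|T|/b_1$.

*Creating a strict gap.* The channel $\mathcal D_\beta$ can be implemented by handing the qubit to the environment $E$ with probability $4\beta/3$ and replacing it by $\pi$. The environment can thus produce a $\beta$-random set of the input qubits. Data processing gives
$$\mathbb E_TI(M;T)_{\psi_1}\le I(M;E)=S(\rho_1)-I_c(\rho_1)\le10\delta b_1.$$
The marginal of $\psi_1$ on $M$ is maximally mixed. So $\Delta((\psi_1)_{MT})=I(M;T)+\Delta((\rho_1)_T)$, and Lemma 8 yields
$$\mathbb E_T\Delta((\psi_1)_{MT})\le10\delta b_1+\Delta\big(\mathcal D_\beta^{\otimes b_1}(\rho_1)\big).$$

Append $\lceil120\delta b_1\rceil$ qubits in the state $|0\rangle$, on which $\Theta$ acts trivially. Each adds $\beta\le1/4$ to the left side and $1-h(2\beta/3)>0.34$ to the last term. This proves claim 2. The coherent information is unchanged and is at least $(Q-11\delta)b_1$. For small $\delta$, the other three claims follow. ∎

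The operator $\Theta$ has rational entries. Claims 1–3 are stable under small changes of $\mathcal G$, so we may assume that $\mathcal G$ has a basis with algebraic entries. These data do not depend on the block length and are built into our algorithms.

### 5.2 Inner codes for qubits

**Lemma 11.** *If $0<\beta<1/4$ and $0<R<Q(\mathcal D_\beta)$, then $(R,\beta)$ is admissible.*

*Proof.* Take the data of Lemma 10. Put $w:=rb$, $v:=\lfloor\beta w\rfloor$, $k:=\lceil Rw\rceil$ and $d:=\dim\mathcal G$. Call a quantity *small* if it is $2^{-\Omega(w)}$. Choose
$$\mathbb E_T\Delta(\psi_{MT})<\vartheta_1<\vartheta_2<\vartheta_3<\Delta\big(\mathcal D_\beta^{\otimes b}(\rho)\big),$$
and set $\kappa:=2^{r\vartheta_1}$ and $L:=\lceil2^{r\vartheta_2}\rceil$.

Let $\mathcal U_j$ apply a uniformly random Pauli operator of weight $j$. This channel commutes with $\mathsf G_w$, and it equals $\mathbb E_g[g^\dagger eg]$ for every $e$ of weight $j$. Since $j$ is a mode of the binomial distribution with mean $j$,
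$$(w+1)\mathcal D_{j/w}^{\otimes w}-\mathcal U_j\quad\text{is completely positive.}\tag{4}$$

*A test.* Measure $\{\Theta,\mathbb 1-\Theta\}$ on each of the $r$ groups of $b$ qubits. Let $\Gamma'$ be the effect that at least $0.85r$ groups accept. By claim 3 and Hoeffding's inequality, it rejects $\mathcal D_\alpha^{\otimes w}(\rho^{\otimes r})$ with small probability, uniformly in $\alpha\le\beta$. For $u>0$,
$$\Gamma'\le e^{-0.85ur}\big(\mathbb 1+(e^u-1)\Theta\big)^{\otimes r}.$$
If $|T|\le v$, the $r$ bounds in claim 4 sum to at most $0.81r$. Hence
$$\|\tau_{T^c}(\Gamma')\|\le\exp\big(r[0.81(e^u-1)-0.85u]\big)=:\gamma,$$
which is small for a suitable fixed $u$.

For $j\le v$, we have $\Delta(\mathcal D_{j/w}^{\otimes b}(\rho))\ge\Delta(\mathcal D_\beta^{\otimes b}(\rho))>\vartheta_3$. Let $\Gamma''$ project onto the sum, over $j\le v$, of typical subspaces of the states $\mathcal D_{j/w}^{\otimes b}(\rho)^{\otimes r}$. The usual typicality bounds are uniform in a fixed dimension. So we can arrange that $\tau(\Gamma'')\le2^{-r\vartheta_3}$ and that each of these states is rejected with small probability.

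Put $\Gamma:=\sqrt{\Gamma'}\,\Gamma''\sqrt{\Gamma'}\le\Gamma'$. By Lemma 18 and (4), for all $j\le v$ and $|T|\le v$,
$$\mathrm{tr}(\mathbb 1-\Gamma)\,\mathcal U_j(\rho^{\otimes r})\text{ is small},\qquad L\tau(\Gamma)\text{ is small},\qquad\|\tau_{T^c}(\Gamma)\|\le\gamma.\tag{5}$$

*The code.* Let $W:\mathbb C^{2^k}\to\mathcal G^{\otimes r}$ be a Haar random isometry. By data processing and claim 1, Lemma 16 applies to the set $\{\mathcal D_\alpha^{\otimes b}:\alpha\le\beta\}$. Let $\mathcal R_W$ maximize the average over $j\le v$ of $F(\mathcal R_W\circ\mathcal U_j\circ[W])$, up to an additive error $2^{-w}$. This is a semidefinite program of size $2^{O(w)}$. By Lemma 16 and (4),
$$1-\mathbb E_WF(\mathcal R_W\circ\mathcal U_j\circ[W])\quad\text{is small for all }j\le v.\tag{6}$$

Draw independent pairs $(g_l,W_l)$ for $l=1,\dots,L$, with $g_l$ uniform in $\mathsf G_w$ and independent of $W_l$. Define
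$$\Gamma_l:=g_l\Gamma g_l^\dagger,\qquad\Sigma:=\sum_l\Gamma_l,\qquad\mu:=\sqrt{2L\tau(\Gamma)+3w\gamma},$$
$$\Lambda_l:=(\Sigma+\mu)^{-1/2}\Gamma_l(\Sigma+\mu)^{-1/2}.$$
The number $\mu$ is small. The inner code is
$$\mathcal P:=\frac1L\sum_l[g_lW_l],\qquad\mathcal R:=\sum_l\mathcal R_{W_l}\circ[g_l^\dagger\sqrt{\Lambda_l}].$$
As in [7], the decoder first measures the classical message $l$ and then recovers the quantum message. Both maps can be computed in time $2^{O(w)}$.

*Property (C).* We have $\mathbb E\,W\pi W^\dagger=\rho^{\otimes r}$ and $\mathbb E\,\Gamma_l=\tau(\Gamma)\mathbb 1$. By Lemma 18, the expected probability of not obtaining the correct $l$ under the noise $\mathcal U_j$ is at most
$$2\,\mathrm{tr}(\mathbb 1-\Gamma)\,\mathcal U_j(\rho^{\otimes r})+4L\tau(\Gamma)+4\mu.$$
This is small by (5). By Lemma 18 and Jensen's inequality, applying $\sqrt{\Lambda_l}$ changes the joint state with the reference by a small amount on average. Together with (6), this shows that $1-\mathbb EF(\mathcal R\circ\mathcal U_j\circ\mathcal P)$ is small. Markov's inequality and a union bound over $j$ give (C), except with small probability.

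*Property (U).* Fix $|T|\le v$. The operators $\tau_{T^c}(\Gamma_l)$ are independent and bounded by $\gamma$. Their sum has mean $L\tau(\Gamma)\mathbb 1$. By Lemma 17, $\|\tau_{T^c}(\Sigma)\|\le\mu^2$ except with probability $2^we^{-3w}$. This allows a union bound over $T$. Since $\Lambda=\Sigma(\Sigma+\mu)^{-1}\le\Sigma/\mu$, we get $\tau_{T^c}(\Lambda)\le\mu\mathbb 1$.

*Property (H).* It suffices to treat $|T|=v$. For a set $T'$ of sites, let $\Psi_{T'}$ be the marginal of $\psi^{\otimes r}$ on all references and the sites in $T'$. Obtain $\Psi^\circ_{T'}$ by setting to zero every eigenvalue above $\kappa/(d^r2^{|T'|})$.

Suppose first that $T'$ is $\beta$-random, and let $T'_i$ be its part in the $i$-th group. In each group, draw an eigenvalue $\lambda_i$ of $\psi_{MT_i'}$ with probability $\lambda_i$. The variables $\log(\lambda_id\,2^{|T'_i|})$ are i.i.d., take finitely many values, and have mean below $\vartheta_1$. The quantity $1-\mathbb E\,\mathrm{tr}\,\Psi^\circ_{T'}$ is the probability that their sum exceeds $r\vartheta_1$, so it is small. Conditioning on $|T'|=v$ costs a factor $O(\sqrt w)$. Call the resulting small number $\epsilon_1$.

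Put $\tilde W:=\sqrt{d^r/2^k}\,W^{\mathsf T}$, acting on the references. Then
$$(\mathbb 1\otimes W)|\Phi\rangle=(\tilde W\otimes\mathbb 1)|\psi\rangle^{\otimes r},\qquad\tilde W\tilde W^\dagger=\frac{d^r}{2^k}\mathbb 1,\qquad\mathbb E\,\tilde W^\dagger\tilde W=\mathbb 1.$$
Let $T_l$ be the set that $g_l$ maps onto $T$. It is a uniformly random set of size $v$. Let $Y_l$ be the operator on $MT$ obtained from $\tilde W_l\Psi^\circ_{T_l}\tilde W_l^\dagger$ by applying the relabelling and the single-site unitaries of $g_l$. Then
$$0\le Y_l\le\kappa\pi,\qquad\sigma_{MT}\ge\frac1L\sum_lY_l.$$
The distribution of $Y_l$ is invariant under Pauli conjugations on $M$ and on $T$. Hence $\mathbb EY_l=(1-\epsilon_1)\pi$.

Apply the lower bound of Lemma 17 with the small parameter $\epsilon_2:=(\kappa/L)^{1/3}$. It gives $\sigma_{MT}\ge(1-\epsilon_1)(1-\epsilon_2)\pi$, except with probability doubly exponentially small in $w$. A union bound over $T$ completes the proof. ∎

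### 5.3 Inner codes in every local dimension

Below the Hamming rate, the Haar random codes of [23] already have the three properties.

**Lemma 12.** *If $q\ge2$, $0<\beta<1/2$ and $0<R<R_q(\beta)$, then $(R,\beta)$ is admissible.*

*Proof.* Put $k:=\lceil Rw\rceil$ and $v:=\lfloor\beta w\rfloor$. Let $J$ be the number of Weyl operators of weight at most $v$. Then $Jq^{k-w}=2^{-\Omega(w)}$.

Draw a Haar random isometry $W$ from $k$ to $w$ sites, and define $\mathsf W(\phi\otimes|e\rangle):=eW\phi$. By Lemma 19, with probability tending to one all singular values of $\mathsf W$ lie in $[1-\epsilon,1+\epsilon]$, where $\epsilon=2^{-\Omega(w)}$. Write $\mathsf W=\mathsf O|\mathsf W|$ with an isometry $\mathsf O$, and set
$$\mathcal P:=[W],\qquad\mathcal R:=\mathrm{tr}_{\mathbb C^J}\circ[\mathsf O^\dagger].$$

Since $\mathsf O^\dagger eW=|\mathsf W|(\mathbb 1\otimes|e\rangle)$, every error $e$ of weight at most $v$ is corrected with fidelity at least $(1-\epsilon)^2$. This gives (C).

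Apply (1) with $O=\mathbb 1$ and $\hat K$ of rank one. It yields
$$(1-\epsilon)^2\pi\le\sigma_{MT}\le(1+\epsilon)^2\pi\qquad(|T|\le v),$$
which contains (H). It also gives $\tau_{T^c}(eWW^\dagger e^\dagger)\le(1+\epsilon)^2q^{k-w}\mathbb 1$ for every $e$. Finally,
$$\Lambda=\mathsf O\mathsf O^\dagger\le(1-\epsilon)^{-2}\sum_eeWW^\dagger e^\dagger.$$
Hence $\|\tau_{T^c}(\Lambda)\|=O(Jq^{k-w})$, which is (U). ∎

## 6 Proofs for the adversarial channel

### 6.1 Proof of the converse

**Lemma 13.** *For $0<p<1$, we have $Q_{\mathrm{adv}}(p)\le Q(\mathcal D_p)$.*

*Proof.* Let $\alpha<p$. Condition the Pauli error of $\mathcal D_\alpha^{\otimes n}$ on having weight at most $pn$. The result is a $\lfloor pn\rfloor$-local attack, and its diamond distance from $\mathcal D_\alpha^{\otimes n}$ tends to zero. Every rate achievable at $p$ is therefore achievable over $\mathcal D_\alpha$. Let $\alpha\to p$ and use the continuity in Fact 15. ∎

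### 6.2 Proof of the direct part

**Lemma 14.** *Let $q\ge2$ and let $(R,\beta)$ be admissible. Then every positive rate below $R$ is efficiently achievable at every $p<\beta$.*

*Proof.* We use inner codes of length $w=\Theta(\log n)$. Fewer than $w$ sites are left over. The sender prepares these in a fixed state and the receiver discards them, so a $t$-local attack induces a $t$-local attack on the other sites. After slightly increasing $p$, we may thus assume $n=mw$.

Given $a$, put
$$\delta:=(\beta-p)/2,\qquad N:=n^{4a+2},\qquad\eta:=N^{-8}.$$
Choose the constant in $w=\Theta(\log n)$ so large that the $(w,k,v,\epsilon)$ inner code $(\mathcal P_0,\mathcal R_0)$ satisfies
$$m\epsilon\le\eta,\qquad me^{-2\delta^2w}\le\eta.\tag{7}$$
The message space is $\mathcal L:=\mathcal H^{\otimes mk}$.

**The encoder.** For each *seed* $s=1,\dots,N$, draw independently a uniform $g_s\in\mathsf G_n$ and a uniform Weyl operator $P_s$ on $\mathcal L$. This list is part of the public code. The sender chooses $s$ uniformly and privately, and applies
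$$[g_s]\circ\mathcal P_0^{\otimes m}\circ[P_s].$$
Let $V_s:=g_sV^{\otimes m}P_s$ be its Stinespring isometry, where $V$ dilates $\mathcal P_0$. The permutation in $g_s$ partitions the sites into $m$ *blocks of $s$*.

**The decoder.** Implement $\mathcal R_0$ by a unitary with ancillas and an acceptance flag. Let $U_s$ apply $g_s^\dagger$, then this unitary on every block, and then $P_s^\dagger$ on the output $\mathcal L$. Each $s$ has its own fresh ancillas, whose initial states we suppress. Let $\mathsf F$ project onto acceptance of all $m$ blocks, and put $Q_s:=U_s^\dagger\mathsf FU_s$.

The receiver measures $\{Q_s,Q_s^\perp\}$ for $s=1,2,\dots$ in turn. At the first acceptance he applies $U_s$ and outputs $\mathcal L$. If no test accepts, he outputs a fixed state.

The inner maps act on $O(\log n)$ sites. They have circuits of polynomial size, computable in polynomial time to any inverse polynomial accuracy. The decoder uses them $O(Nm)$ times. It remains to bound the error.

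**Step 1: operators describing an attack.** Fix $s$ and a set $T$ with $|T|\le pn$. Let $\mathcal B_T$ be the space of operators supported on $T$, with inner product $\tau(K^\dagger K')$. On $\mathcal L\otimes\mathcal B_T$ define
$$\mathsf V(\phi\otimes K):=KV_s\phi,\qquad G:=\mathsf V^\dagger\mathsf V.$$
Call $(s,T)$ *balanced* if $T$ meets every block of $s$ in at most $(p+\delta)w$ sites. By (7) and Hoeffding's inequality for sampling without replacement, this fails with probability at most $\eta$.

Suppose a set $T'\supseteq T$ meets every block of $s$ in at most $v$ sites. By (H), the encoded maximally entangled state has marginal at least $(1-\eta)\pi$ on $MT'$. Let $O\ge0$ be supported on $T'$, and let $x=\sum_i|i\rangle\otimes K_i\in\mathcal L\otimes\mathcal B_T$. Then (1) gives
$$\langle\mathsf Vx|O|\mathsf Vx\rangle\ge(1-\eta)\sum_i\tau(K_i^\dagger OK_i).\tag{8}$$
In particular, $G\ge(1-\eta)\mathbb 1$ for balanced pairs.

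The operator $G$ may have very large eigenvalues, so we cut them off. For balanced pairs, let $\Pi$ project onto the eigenspaces of $G$ with eigenvalue at most $1+\sqrt\eta$. For unbalanced pairs, put $\Pi:=0$. Define
$$\mathsf B:=U_s\mathsf V\Pi,\qquad\mathsf b:=\mathsf F\,\tau_{\mathcal L}(\mathsf B),\qquad\mathsf E:=\mathsf B-\mathbb 1_{\mathcal L}\otimes\mathsf b,$$
$$Y_{s,T}:=\Pi^\perp+\mathsf E^\dagger\mathsf E.$$
Here $\tau_{\mathcal L}$ is the normalized partial trace identifying the input and output copies of $\mathcal L$. The map $\mathbb 1\otimes\mathsf b$ accepts and leaves the message intact, so $\mathsf E$ measures the decoding error. Since $\|\mathsf b\|\le\|\mathsf B\|\le\sqrt2$, we have $0\le Y_{s,T}\le9\cdot\mathbb 1$.

**Step 2: wrong seeds are rejected.** Two independent uniform $w$-element sets share more than $\delta w$ sites with probability at most $2^w(w/n)^{\delta w}=n^{-\Omega(\log n)}$. With probability tending to one, any two blocks of different seeds therefore share at most $\delta w$ sites. We consider lists with this property.

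Let $(s,T)$ be balanced and $s'\ne s$. Some block $C$ of $s'$ has $|C\cap T|\le pw$. Let $\Lambda_C$ be the acceptance operator of that block under the seed $s'$. By (U), $\tau(K^\dagger\Lambda_CK)\le\eta\,\tau(K^\dagger K)$ for all $K\in\mathcal B_T$.

The set $T\cup C$ meets every block of $s$ in at most $v$ sites. Apply (8) with $O=\mathbb 1-\Lambda_C$. For $x$ in the range of $\Pi$, we obtain
$$\|Q_{s'}\mathsf Vx\|^2\le\langle\mathsf Vx|\Lambda_C|\mathsf Vx\rangle\le\big(1+\sqrt\eta-(1-\eta)^2\big)\|x\|^2\le3\sqrt\eta\,\|x\|^2.$$
Put $Z_s:=Q_{s-1}^\perp\cdots Q_1^\perp$. Telescoping gives $\mathbb 1-Z_s=\sum_{j<s}Q_{s-1}^\perp\cdots Q_{j+1}^\perp Q_j$. Hence
$$\|(\mathbb 1-Z_s)\mathsf V\Pi\|\le\sqrt3\,N\eta^{1/4}=\sqrt3/N.\tag{9}$$
For unbalanced pairs, (9) holds trivially.

**Step 3: robustification.** Fix $T$. We claim that the unconditioned average over $(g_s,P_s)$ satisfies
$$\mathbb E\,Y_{s,T}\le11\sqrt\eta\;\mathbb 1.\tag{10}$$

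Replace $(g_s,P_s)$ by $(ug_s,P_sP)$, where $u$ and $P$ are Weyl operators. This preserves the distribution and the blocks. Let $\mathsf U$ be the unitary $\phi\otimes K\mapsto P\phi\otimes u^\dagger Ku$. The operators of Step 1 transform as
$$\mathsf V\mapsto u\mathsf V\mathsf U,\qquad\Pi\mapsto\mathsf U^\dagger\Pi\mathsf U,\qquad\mathsf E\mapsto P^\dagger\mathsf E\mathsf U.$$
Thus $\mathbb EY_{s,T}$ commutes with all these unitaries $\mathsf U$. Conjugation by Weyl operators acts on the Weyl basis of $\mathcal B_T$ by distinct characters. It follows that $\mathbb EY_{s,T}$ is $\mathbb 1_{\mathcal L}$ tensored with an operator diagonal in that basis. Its eigenvalues are $\mathbb E\langle Y_{s,T}\rangle_e$, where
$$\langle Y\rangle_e:=\tau\big((\mathbb 1\otimes\langle e|)\,Y\,(\mathbb 1\otimes|e\rangle)\big).$$

Let $(s,T)$ be balanced. Since $eV_s$ is an isometry, $\langle G\rangle_e=1$. Comparing eigenvalues gives
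$$\Pi^\perp\le\Pi^\perp G\le\frac2{\sqrt\eta}\big(G-(1-\eta)\mathbb 1\big).$$
Hence $\langle\Pi^\perp\rangle_e\le\langle\Pi^\perp G\rangle_e\le2\sqrt\eta$.

Equip maps defined on $\mathcal L$ with the normalized Hilbert–Schmidt norm. Then $\langle\mathsf E^\dagger\mathsf E\rangle_e$ is the squared distance of $\mathsf B(\mathbb 1\otimes|e\rangle)$ from the subspace of maps $\mathbb 1\otimes|f\rangle$ with $\mathsf Ff=f$. We have
$$\mathsf B(\mathbb 1\otimes|e\rangle)=U_seV_s-U_s\mathsf V\Pi^\perp(\mathbb 1\otimes|e\rangle).$$
The first term has squared distance $1-F_{s,e}$ from that subspace, where
$$F_{s,e}:=F\big(\mathcal R_0^{\otimes m}\circ[g_s^\dagger eg_s]\circ\mathcal P_0^{\otimes m}\big).$$
The second term has squared norm $\langle\Pi^\perp G\rangle_e$. Therefore
$$\langle\mathsf E^\dagger\mathsf E\rangle_e\le2(1-F_{s,e})+4\sqrt\eta.$$

The number $F_{s,e}$ is a product of $m$ block fidelities. On each block, the error $g_s^\dagger eg_s$ has a $\mathsf G_w$-invariant distribution. Its weight there exceeds $v$ with probability at most $e^{-2\delta^2w}$. By (C) and (7), $\mathbb E(1-F_{s,e})\le2\eta$.

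Unbalanced pairs have $Y_{s,T}=\mathbb 1$ and contribute at most $\eta$. Altogether $\mathbb E\langle Y_{s,T}\rangle_e\le5\eta+6\sqrt\eta$, which proves (10).

**Step 4: elimination.** For fixed $T$, the operators $Y_{s,T}$ are independent and act in dimension at most $q^{3n}$. By (10), their sum has mean at most $\mathbb 1$. Apply Lemma 17 with $B=9$ and $x=40n\log q$, and take a union bound over $T$. With probability at least $1-e^{-n}$,
$$\frac1N\sum_sY_{s,T}\le\nu\mathbb 1\quad\text{for all }|T|\le pn,\qquad\nu:=\frac{40n\log q}N.\tag{11}$$
So with probability tending to one, the list satisfies both (9) and (11). Fix such a list.

**Step 5: the error of the code.** Let the attack have Kraus operators $K_i$ supported on sets $T_i$ with $|T_i|\le pn$. Let $\phi$ be any pure state of $\mathcal L$ and a reference, and put $x_i:=\phi\otimes K_i$. For families of vectors write
$$\|y\|_*^2:=\frac1N\sum_{s,i}\|y_{s,i}\|^2.$$
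In the term $(s,i)$, all operators are those of the pair $(s,T_i)$, extended by the identity on the reference.

The attack is trace preserving, so $\|x\|_*=\|\mathsf Vx\|_*=1$. By (11), $\|\Pi^\perp x\|_*^2\le\nu$ and $\|\mathsf Ex\|_*^2\le\nu$. The lower bound on $G$ gives
$$\|\mathsf Bx\|_*^2=\|\mathsf V\Pi x\|_*^2\ge(1-\eta)(1-\nu).$$
Since $\Pi$ commutes with $G$, the vectors $\mathsf V\Pi x_i$ and $\mathsf V\Pi^\perp x_i$ are orthogonal. Consequently
$$\|\mathsf V\Pi^\perp x\|_*^2\le\eta+\nu.\tag{12}$$

Let $\mathsf T:=|\phi\rangle\langle\phi|\otimes\mathsf F$, and let $f$ be the fidelity of the decoded state with $\phi$. Keeping only the event that the decoder stops at the true seed gives $f\ge\|\mathsf TU_sZ_s\mathsf Vx\|_*^2$. We also have $(\mathbb 1-\mathsf T)\mathsf Bx=(\mathbb 1-\mathsf T)\mathsf Ex$. By (9) and (12),
$$\sqrt f\ge\|\mathsf Bx\|_*-\|\mathsf Ex\|_*-\frac{\sqrt3}N-\sqrt{\eta+\nu}=1-O(\sqrt\nu).$$
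The trace distance from $\phi$ is at most $\sqrt{1-f}=O(\nu^{1/4})=O(n^{-a-1/4})$. This is uniform in $\phi$ and in the attack. For large $n$, the diamond norm error, including the circuit approximations, is therefore at most $n^{-a}$. ∎

*Proof of Theorem 4.* Lemma 13 gives the upper bound. Let $0<R<Q(\mathcal D_p)$. By Fact 15, $p<1/4$, and there are $\beta\in(p,1/4)$ and $R'$ with $R<R'<Q(\mathcal D_\beta)$. Lemma 11 shows that $(R',\beta)$ is admissible, and Lemma 14 applies. ∎

*Proof of Theorem 5.* Choose $\beta\in(p,1/2)$ and $R'$ with $R<R'<R_q(\beta)$. Apply Lemmas 12 and 14. ∎

## 7 Concluding remarks and future work

For qubits, an adaptive jammer who corrupts a fraction $p$ of the positions permits exactly the rates of independent depolarizing noise. Every rate below this capacity is reached in polynomial time and without a key.

The construction has three limitations. The codes are sampled at random, their error is inverse polynomial, and the degree of the running time grows as the rate approaches capacity. A deterministic construction with exponentially small error would be a natural next goal.

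Two questions about capacity remain. For $q>2$, Theorem 5 gives the Hamming rate, and we have not shown that the depolarizing capacity is attained. Also, our hiding property concerns sets of sites. It does not control Kraus operators that superpose different supports, so the questions of [21] on capacity and efficiency are not settled here for that wider model.

## A Auxiliary results

**Fact 15.** *The function $p\mapsto Q(\mathcal D_p)$ is continuous [22] and vanishes for $1/4\le p\le1$, where the channel is antidegradable [8]. For every $\delta>0$ and all large $b$, there are $k\ge(Q(\mathcal D_p)-\delta)b$ and a state $\rho$ of rank at most $2^k$ with $I_c(\rho,\mathcal D_p^{\otimes b})\ge k-\delta b$.*

For the last statement, take the input of an entanglement generation code [11]. Then apply data processing and continuity of entropy to its decoded output.

**Lemma 16** (random codes for compound channels [5], [7, Lemma 13]). *Let $\mathcal J$ be a set of channels between fixed finite-dimensional spaces. Let $\rho$ be maximally mixed on an input subspace $\mathcal G$, and let $0<R'<\inf_{\mathcal N\in\mathcal J}I_c(\rho,\mathcal N)$. There is $c>0$ such that the following holds for large $r$ and $k\le rR'$. For a Haar random isometry $W:\mathbb C^{2^k}\to\mathcal G^{\otimes r}$, there are channels $\mathcal R_W$ with*
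$$\mathbb E_WF(\mathcal R_W\circ\mathcal N^{\otimes r}\circ[W])\ge1-2^{-cr}\qquad\text{for all }\mathcal N\in\mathcal J.$$

This is the Haar-averaged estimate proved in [5] before a single code is selected. In [7] it is stated with a unitary design, which gives the same bound.

**Lemma 17** (matrix Chernoff bounds [26]). *Let $X$ be a sum of independent random $d\times d$ matrices, each between $0$ and $B\mathbb 1$.*

1. *If $\mathbb EX\le\mu\mathbb 1$, then $\Pr[\|X\|\ge x]\le d\,e^{(2\mu-x)/B}$.*
2. *If $\mathbb EX=\mu\mathbb 1$ and $0<\epsilon<1$, then $\Pr[X\not\ge(1-\epsilon)\mu\mathbb 1]\le d\,e^{-\epsilon^2\mu/(2B)}$.*

**Lemma 18** (Hayashi–Nagaoka inequality [19] and gentle measurement [27]). *Let $0\le A\le\mathbb 1$, let $B>0$, and let $\xi$ be a state. Then*
$$\mathbb 1-(A+B)^{-1/2}A(A+B)^{-1/2}\le2(\mathbb 1-A)+4B,$$
$$\|\xi-\sqrt A\,\xi\sqrt A\|_1\le2\sqrt{1-\mathrm{tr}\,A\xi}.$$

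**Lemma 19** ([23]). *There is a universal constant $C$ with the following property. Let $e_1,\dots,e_J$ be Hilbert–Schmidt orthogonal unitaries on $\mathbb C^d$, and let $W:\mathbb C^K\to\mathbb C^d$ be a Haar random isometry. Suppose that*
$$\epsilon:=3\Big(\sqrt{KJ/d}+C\sqrt{J(\log d)^3/d}\Big)<1.$$
*Then with probability at least $1-2d^{-(\log d)^2}$, all singular values of $\sum_je_jW\otimes\langle j|$ lie in $[1-\epsilon,1+\epsilon]$.*
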